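\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode,float}
\usepackage{hyperref}

\newcommand{\eps}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\iprod}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\herdisc}{herdisc}
\DeclareMathOperator{\opt}{opt}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Private Release of Arbitrarily Many Adaptive Linear Queries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study differentially private answers to adaptively chosen linear queries over a universe of size $N$. Nikolov and Tang recently gave a mechanism whose error on $m$ such queries exceeds the factorization norm $\gamma_2$ by a factor of roughly $\log^3N\log^2m$. We give a mechanism whose competitive ratio does not depend on $m$ at all. For counting queries, fixed privacy parameters and failure probability $1/N$, its maximum error is at all times within $O(\sqrt{\log N})$ of the maximum error of the best offline factorization mechanism. It is also within $\mathrm{polylog}(N)$ of the error of every offline private mechanism. The analyst may go on forever, and may submit exponentially large batches, such as those that encode vector-valued queries. The proof uses a minimax argument and a Bayesian strategy that keeps its posterior subgaussian, and the mechanism is not computationally efficient.

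We also show that the ratio $\sqrt{\log N}$ is optimal, even for obliviously chosen queries.
\end{abstract}

\section{Introduction}
An analyst who works with sensitive data usually decides what to ask next by looking at the answers so far. A differentially private mechanism serving this analyst must answer each query on arrival, and must stay accurate when later queries are correlated with its own noise. The question of this paper is how much accuracy it loses against an offline mechanism that is given all the queries at once.

\begin{definition}[Differential privacy \cite{DMNS06}]
A mechanism $\mathcal M$ is $(\eps,\delta)$-differentially private if $\Pr[\mathcal M(X)\in S]\le e^\eps\Pr[\mathcal M(X')\in S]+\delta$ for all events $S$ and all datasets $X,X'$ that differ by the addition or removal of one point.
\end{definition}

Nikolov and Tang \cite{NT26} showed that, for linear queries, the loss is polylogarithmic in the universe size and in the number of queries. The second dependence matters. A single vector-valued query, such as a gradient whose error is measured in $\ell_2$, amounts to exponentially many scalar queries, and then $\log m$ is polynomial in the dimension. We remove this dependence and determine the right dependence on the universe size.

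\subsection*{Linear Queries and Factorization Mechanisms}
We identify a dataset over the universe $[N]$ with its histogram $h\in\mathbb Z_{\ge0}^N$, whose size is unrestricted. A linear query is a vector $q\in\R^N$, and its answer is $\iprod qh$. It is a counting query if $q\in\{0,1\}^N$. A workload of $m$ queries is an $m\times N$ matrix $Q$.

A factorization mechanism \cite{LMHMR15,ENU20} writes $Q=LR$ with $\|R\|_{1\to2}\le1$ and releases $Qh+O(\sqrt{\log(1/\delta)}/\eps)\,Lg$, where $g$ is a standard Gaussian vector. The norm $\gamma_2(Q)$, the least possible $\|L\|_{2\to\infty}$, measures the error on one query. We use a benchmark that measures the maximum error.

\begin{definition}[Gaussian factorization norm]
For $p\ge2$, let
\[
\lambda_p(Q)=\inf\big\{(\E\|Lg\|_\infty^p)^{1/p}: Q=LR,\ \|R\|_{1\to2}\le1\big\}.
\]
\end{definition}

The case $p=2$ is the constant $\lambda$ of Dadush, Nikolov, Talwar and Tomczak-Jaegermann \cite{DNTT18}. By Gaussian concentration, both $(\E\|Lg\|_\infty^p)^{1/p}$ and the $(1-e^{-p})$-quantile of $\|Lg\|_\infty$ are within constant factors of $\E\|Lg\|_\infty+\sqrt p\,\|L\|_{2\to\infty}$. So, apart from the privacy factor, $\lambda_p(Q)$ is the error of the best factorization mechanism at failure probability $e^{-p}$. It also follows that
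\begin{equation}\label{eq:compare}
\lambda_p(Q)\lesssim\gamma_2(Q)\sqrt{p+\log m}\qquad\text{and}\qquad\lambda_p(Q)\lesssim\sqrt p\,\lambda_2(Q).
\end{equation}

\subsection*{Our Results}
We let the analyst submit a finite batch of queries in each round, for any number of rounds. Let $Q_t$ consist of the queries of the first $t$ rounds.

\begin{theorem}[Main Upper Bound, Informal; see Theorem~\ref{thm:ub}]\label{thm:ub-informal}
There is an $(\eps,\delta)$-differentially private mechanism for adaptively chosen counting queries such that, with probability $1-\beta$, its error in every round $t$ is
\[
O\Big(\frac{\log(1/\delta)}{\eps}\sqrt{\log(N/\beta)}\cdot\lambda_{p}(Q_t)\Big),\qquad p=\log\frac{\min\{t,N\}}{\beta}.
\]
\end{theorem}

The formal version covers real-valued queries. For $\beta=1/N$ we have $p\le2\log(1/\beta)$. So for fixed $\eps$ and $\delta$, the mechanism is $O(\sqrt{\log N})$-competitive with the best offline factorization mechanism of the same failure probability. It is also $O(\log^{9/2}N)$-competitive with \emph{every} offline private mechanism (Corollary~\ref{cor:opt}). For datasets of unrestricted size, the gap between offline and adaptive queries is therefore bounded by a function of $N$ alone.

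For comparison, the main theorem of \cite{NT26} gives, up to a further logarithmic factor in the range of the queries, error
\[
O\Big(\gamma_2(Q)\log^3N\cdot\frac{\log m\sqrt{\log(1/\delta)}+\sqrt{\log m}\log(1/\delta)}{\eps}\cdot\log\frac m\beta\Big).
\]
By \eqref{eq:compare}, our bound is never more than $O(\gamma_2(Q)\sqrt{\log(N/\beta)\log(m/\beta)}\,\log(1/\delta)/\eps)$, and it can be polynomially smaller than $\gamma_2(Q)\sqrt{\log m}$. For example, take the rows of a $0/1$ Hadamard matrix together with all subsets of a fixed set of $\sqrt N$ points. Then $\gamma_2(Q)\sqrt{\log m}\asymp N^{3/4}$, and the bound of \cite{NT26} exceeds $N^{3/2}$. Our bound is $O(\sqrt N\log N)$.

The proof has three parts.
\begin{enumerate}
\item \emph{An online factorization that may forget.} We maintain a precision matrix $P$ with bounded diagonal, such that noise with covariance $P^{-1}$ has small maximum error on the queries so far. The matrix may shrink as well as grow. Each diagonal entry has total variation $O(\log N)$.
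\item \emph{A subgaussian posterior.} By the minimax theorem we may assume a known prior on the dataset and the analyst. Whenever the posterior is not subgaussian with respect to $P^{-1}$, we run a private test along the worst direction. The tests cost an individual $O(1)$ per unit of variation of their diagonal entry, with exponential tails. The logarithm paid for adaptivity is thus added to the logarithm paid for being online, and does not multiply it.
\item \emph{Online chaining.} An online form of the majorizing measure theorem replaces the union bound over the queries.
\end{enumerate}

Our second result shows that the competitive ratio cannot be improved.

\begin{theorem}[Main Lower Bound, Informal; see Theorem~\ref{thm:lb}]
Let $N^{-\Omega(1)}\le\delta\ll\eps^2\le 1$. For every online $(\eps,\delta)$-differentially private mechanism there is an oblivious sequence of counting queries on which its error is $\Omega(\sqrt{\log N})$ times that of the best offline factorization mechanism.
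\end{theorem}

\paragraph{What remains open.} The strongest natural statement would be an $O(\sqrt{\log N})$ ratio against every offline mechanism, for all privacy and confidence parameters. We do not prove this, and three gaps remain. Our upper and lower bounds differ by a factor $\sqrt{\log(1/\delta)}$. For constant $\beta$, the benchmark $\lambda_p$ can exceed $\lambda_2$ by a factor $\sqrt{\log\min\{t,N\}}$. Against arbitrary mechanisms, we only place the exponent of $\log N$ between $1/2$ and $9/2$. In addition, our mechanism is not efficient, unlike that of \cite{NT26}.

\subsection*{Related Works}
The closest work is \cite{NT26}, which combines the online factorization of Nikolov, Tang and Ullman \cite{NTU26} with a layered iterative database construction \cite{GRU12}. It also proves a lower bound of $\Omega(\gamma_2(Q)\sqrt{\log N}/\log\log N)$ using binary search. The comparison between offline, oblivious and adaptive queries goes back to Bun, Steinke and Ullman \cite{BSU17}. Our lower bound keeps the binary search and analyzes it in the style of fingerprinting attacks \cite{BUV14}.

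We borrow several other ideas. Charging an individual only for positive tests that involve them is due to Kaplan, Mansour and Stemmer \cite{KMS21} and Cohen and Lyu \cite{CL23}. Elder \cite{Eld16} used subgaussian posteriors for accuracy against adaptive analysts, for priors under which subgaussianity holds automatically. Our factorization uses the exponential weights of online load balancing \cite{AAFPW97}, and its potential is modeled on the dual program for $\lambda_2$ in \cite{DNTT18}. The reduction to a bounded domain by a uniform shift follows \cite{BDKT12,NT26}.

\section{Preliminaries}
\subsection{Notational Conventions}
Logarithms are natural. We write $A\lesssim B$ if $A\le CB$ for an absolute constant $C$. The symbol $g$ denotes a standard Gaussian vector, and $\|\xi\|_{L_p}=(\E|\xi|^p)^{1/p}$. A standard Gaussian scalar has $L_p$ norm between $\sqrt p/2$ and $\sqrt p$. For a matrix, $\|\cdot\|_{1\to2}$ is the largest column norm, $\|\cdot\|_{2\to\infty}$ is the largest row norm, and $\|\cdot\|_{\tr}$ is the trace norm. We put $\|v\|_\Sigma=(v^T\Sigma v)^{1/2}$.

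In the upper bound, queries take values in $[-\kappa,\kappa]$ with $\kappa\ge1$. We assume $N\ge2$ and $0<\beta\le1/10$, and write
\[
H=\log(N\kappa/\beta),\qquad p_t=\log(\min\{t,N\kappa\}/\beta),\qquad F_t(\Sigma)=\big\|\,\|Q_t\Sigma^{1/2}g\|_\infty\big\|_{L_{p_t}}.
\]
Both $F_t$ and $\lambda_{p_t}(Q_t)$ are nondecreasing in $t$. The function $F_t$ is smooth on positive definite matrices, monotone in the semidefinite order, and homogeneous of degree $1/2$. The map $X\mapsto F_t(XX^T)$ is a seminorm on $N\times N$ matrices.

\subsection{Interactive Differential Privacy}
In each round the analyst submits a batch and receives an answer to every query in it. An adaptive analyst may choose each batch as a randomized function of the earlier answers, and may know the dataset. An oblivious analyst fixes the batches in advance. A mechanism is $(\eps,\delta)$-differentially private if the transcript is, for every fixed adaptive analyst.

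\subsection{Two Results on Gaussian Processes}
\begin{theorem}[Majorizing measure theorem {\cite[Chapter~2]{Tal14}}]\label{thm:mmt}
Every finite subset $T$ of a Euclidean space has partitions $\mathcal A_0,\mathcal A_1,\dots$ with $|\mathcal A_j|\le2^{2^j}$ such that every $q\in T$ satisfies $\sum_j2^{j/2}\diam A_j(q)\lesssim\E\max_{v\in T}\iprod vg$. Here $A_j(q)$ is the cell of $\mathcal A_j$ containing $q$.
\end{theorem}

Let $\herdisc(Q)=\max_{S\subseteq[N]}\min_{x\in\{\pm1\}^S}\|Q_Sx\|_\infty$, where $Q_S$ consists of the columns indexed by $S$. The next theorem is used only in Corollary~\ref{cor:opt}.

\begin{theorem}[\cite{DNTT18}]\label{thm:dntt}
Every matrix $Q$ with $N\ge2$ columns satisfies $\lambda_2(Q)\lesssim\log^{5/2}N\cdot\herdisc(Q)$.
\end{theorem}

\section{Online Factorization and Online Chaining}
The two algorithms of this section are deterministic and see only the queries.

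\subsection{Factorization with Forgetting}
\begin{lemma}\label{lem:geometry}
There is an online algorithm that maintains a number $\alpha$ and a matrix $P$ with the following properties. The matrix starts at $0$ and changes in steps $P\gets P\pm\Delta$ with $\Delta\succeq0$.
\begin{enumerate}
\item[(a)] After round $t$, we have $P\succ0$, $\max_iP_{ii}\le1$, $F_t(P^{-1})\le16\alpha$, and $\alpha\le2\max\{1,\lambda_{p_t}(Q_t)\}$.
\item[(b)] For each $i$, the sum of $\Delta_{ii}$ over all steps is at most $C_1H$, for an absolute constant $C_1$.
\item[(c)] The pair $(P,\alpha)$ changes in at most $O(NH^2)$ rounds.
\end{enumerate}
\end{lemma}

The state of the algorithm is a matrix $Y\succ0$ and a positive diagonal matrix $D$ with entries $D_i$. They determine
\[
P=Y^{1/2}(Y^{1/2}DY^{1/2})^{-2/3}Y^{1/2},\qquad\text{the positive definite solution of }PDPDP=Y.
\]
The following facts are proved in Appendix~\ref{app}.

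\begin{lemma}\label{lem:matrix}
Let $S\succ0$.
\begin{enumerate}
\item[(i)] If $D_i$ increases and $Y$ is fixed, then $P$ decreases in the semidefinite order, and $\partial\tr(DP)/\partial D_i=P_{ii}/3$.
\item[(ii)] If $D$ is fixed and $\dot Y=PDM+MDP$ with $M\succeq0$, then $\dot P\succeq0$ and $\tr(D\dot P)=\frac23\tr(MP^{-1})$. Moreover, $\|Y^{1/2}S\|_{\tr}$ has derivative at most $\|P^{-1/2}MS\|_{\tr}$.
\item[(iii)] $3\tr(DP)\le2\|Y^{1/2}S\|_{\tr}+\tr(DS^{-2})$.
\end{enumerate}
\end{lemma}

\begin{algorithm}[H]
\caption{Factorization with Forgetting}\label{alg:geometry}
\begin{algorithmic}[1]
\State $D\gets I$
\For{$t=1,2,\dots$}
\State $\alpha\gets$ the least power of two that is at least $\max\{1,\lambda_{p_t}(Q_t)\}$, and $F\gets F_t/\alpha$
\State If $t=1$ or $\alpha$ has changed, start a new \emph{phase} by setting $Y\gets I$
\While{$F(P^{-1})>8$}
\State \emph{Refine:} follow $\dot Y=PDM+MDP$ with $M=2\nabla F(P^{-1})$, and stop when
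\Statex \hspace{5em} $F(P^{-1})=4$ or the increase $\Delta$ in $P$ has $\max_i\Delta_{ii}=1$
\State \emph{Reweight:} $D_i\gets(1+\Delta_{ii}/4)D_i$ for all $i$
\State \emph{Cap:} for each $i$ in turn, raise $D_i$ continuously until $P_{ii}\le4$
\EndWhile
\State Report $P/4$ and $\alpha$
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Lemma~\ref{lem:geometry}]
We analyze Algorithm~\ref{alg:geometry} on an arbitrary finite sequence of batches. In this proof $P$ is the internal matrix, four times the reported one.

Monotonicity of $F$ gives $M\succeq0$, and homogeneity gives $\tr(MP^{-1})=F(P^{-1})$. By Lemma~\ref{lem:matrix}(ii), during a refinement $P$ increases and $\tr(D\dot P)\ge8/3$. The flow is smooth and $P$ stays in a compact set of positive definite matrices, so the refinement ends in finite time. Reweighting and capping decrease $P$. A phase begins with $P=D^{-2/3}\preceq I$; we record this as one step that removes the old matrix and one that adds the new one.

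\emph{The potential.} Fix a phase, and take a nearly optimal factorization $LR$ for its last round. Put $P^*=(R^TR+I)/2$ and $S=(P^*)^{-1/2}$. Then $P^*_{ii}\le1$ and $S\preceq\sqrt2I$. Since $LRS^2R^TL^T\preceq2LL^T$, we have $F(S^2)\le2$ throughout the phase. Define
\[
\Phi=3\tr(DP)-2\|Y^{1/2}S\|_{\tr}.
\]
By Lemma~\ref{lem:matrix}(iii), $\Phi\le\tr D$ always. At the start of the phase, $\Phi\ge-2\tr S\ge-3N$.

Consider a refinement. The seminorm $X\mapsto F(XX^T)$ has derivative $\tr(P^{-1/2}MX)$ at $P^{-1/2}$ in direction $X$. By the triangle inequality, this derivative is at most $F(XX^T)$. Taking $X=SO$ and maximizing over orthogonal matrices $O$ gives $\|P^{-1/2}MS\|_{\tr}\le F(S^2)\le2$. As $F(P^{-1})\ge4$, Lemma~\ref{lem:matrix}(ii) yields
\[
\dot\Phi\ge2F(P^{-1})-4\ge F(P^{-1})\ge\tr(D\dot P).
\]
So a refinement raises $\Phi$ by at least $\tr(D\Delta)$. The reweighting that follows raises $\tr D$ by $\tr(D\Delta)/4$ and does not lower $\Phi$. During capping, $\partial\Phi/\partial D_i=P_{ii}\ge4$. Hence $\tr D$ has always grown by at most a quarter of the growth of $\Phi$. If $D^0$ is the value of $D$ at the start of the phase, then
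\[
\tr D-\tr D^0\le\tfrac14(\tr D+3N),\qquad\text{and so}\qquad\tr D\le3\tr D^0.
\]
In particular, capping terminates.

\emph{Variation.} The factorization with $R=I$ gives $\lambda_{p_t}(Q_t)\le\kappa N\sqrt H$. So there are $O(H)$ phases, and $D_i\le e^{O(H)}$ always. Each reweighting multiplies $D_i$ by at least $e^{\Delta_{ii}/5}$. Refinements therefore raise $P_{ii}$ by $O(H)$ in total, and so do the starts of phases. The total decrease is at most the total increase, which proves (b).

\emph{Number of refinements.} By (b), at most $O(NH)$ refinements end with $\max_i\Delta_{ii}=1$. Any other refinement takes $F(P^{-1})$ from above $8$ to $4$, so the new $P$ is not dominated by four times the old one. It therefore multiplies $\det P$ by at least $4$. Within a phase, $\det Y=(\det P)^3(\det D)^2$ starts at $1$ and never decreases. It is at most $e^{O(NH)}$, because $P_{ii}\le5$. So each phase has $O(NH)$ such refinements. This proves (c) and the termination of the loop. Part (a) is the exit condition of the loop.
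\end{proof}

\subsection{Chaining}
\begin{lemma}\label{lem:chaining}
Let $p\ge2$ and $w>0$ be given, and let $j_0=\lceil\log_2p\rceil$. Points from a known finite subset $\cQ$ of a Euclidean space arrive online. Suppose that the set $T$ of points seen always satisfies $\|\max_{q\in T}|\iprod qg|\|_{L_p}\le w$. Then each $q$ can be written, when it arrives, as a finite sum $q=\sum_{j\ge j_0}v_j(q)$ such that
\[
\sum_j2^{j/2}\|v_j(q)\|\lesssim w,
\]
and such that at most $2^{2^{j+3}}$ distinct vectors are ever used as $v_j$.
\end{lemma}

\begin{proof}
All points have norm at most $\rho=2w/\sqrt p$. Choose $J\ge j_0$ with $2^{2^J}\ge|\cQ|$. Put $n=2^{2^{J+1}}$ and $n_j=n2^{-2^{j+1}}$ for $j_0\le j\le J$. We keep a list of points, with repetitions allowed. Let $r_j(q)$ be the least radius of a closed ball around $q$ that holds $n_j$ entries of the list, or $2\rho$ if there is no such ball. When $q$ arrives, we append copies of it for as long as
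\begin{equation}\label{eq:append}
\sum_{j=j_0}^J2^{j/2}r_j(q)>C_0w,
\end{equation}
where $C_0$ is a large constant.

We claim that the list never reaches length $n$. Suppose it does, and apply Theorem~\ref{thm:mmt} to the points seen so far. Call an entry $j$-early if fewer than $n_j$ previous entries lie in its cell of $\mathcal A_j$. At most a $2^{-2^j}$ fraction of the entries are $j$-early. Any other entry $q$ had $r_j(q)\le\diam A_j(q)$ when it was appended. So the left side of \eqref{eq:append}, averaged over the $n$ entries, is at most
\[
O(w)+2\rho\sum_j2^{j/2}2^{-2^j}=O(w).
\]
This contradicts \eqref{eq:append} if $C_0$ is large enough.

Now suppose that \eqref{eq:append} has become false for $q$. For each $j$, round $r_j(q)$ up to the nearest number $r=2\rho2^{-l}$ with $l\in\{0,\dots,j\}$. We keep a set $T_{j,l}$, initially empty, and insert $q$ if this set has no point within distance $2r$ of $q$. Let $\pi_j(q)$ be a nearest point of $T_{j,l}$ to $q$. Then
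\[
\|q-\pi_j(q)\|\le2r\le4r_j(q)+4\rho2^{-j}.
\]
The set $T_{j,0}$ has at most one point. For $l\ge1$, the balls of radius $r$ around the points of $T_{j,l}$ are disjoint, and each holds $n_j$ entries. So $\pi_j$ takes at most $(j+1)2^{2^{j+1}}\le2^{2^{j+2}}$ values.

Set $\pi_{j_0-1}(q)=0$, $\pi_{J+1}(q)=q$, and $v_j(q)=\pi_j(q)-\pi_{j-1}(q)$. The bound on the number of vectors follows. By the triangle inequality,
\[
\sum_j2^{j/2}\|v_j(q)\|\lesssim2^{j_0/2}\rho+\sum_{j=j_0}^J2^{j/2}\|q-\pi_j(q)\|\lesssim w.\qedhere
\]
\end{proof}

\section{Lower Bound on the Competitive Ratio}
In a plain binary search, the offline mechanism also pays a growing factor, because it must answer prefix sums. We avoid this by asking for a whole histogram at each step of the search.

Let the universe be $\{0,1\}^{2\ell}$, so that $N=4^\ell$, and put $n=2^\ell$. Fix $\sigma\in\{0,1\}^{2\ell}$. The \emph{cells} of round $t\in[\ell]$ are the $n$ strings of length $t+\ell$ that extend $\sigma_{\le t}$, each viewed as the set of its extensions. The batch of round $t$ consists of the indicators of all unions of these cells. Call the resulting workload $Q^\sigma$.

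\begin{theorem}[Main Lower Bound, Formal]\label{thm:lb}
Let $0<\eps\le1$, $1\le b\le\ell/900$, and $\delta\le\eps e^{-b}/10$. Then $\lambda_p(Q^\sigma)\lesssim n$ for all $\sigma$ and all $2\le p\le n/\ell$. If an online $(\eps,\delta)$-differentially private mechanism has maximum error at most $\alpha$ with probability $9/10$, on every dataset and every $Q^\sigma$, then
\[
\alpha\gtrsim n\sqrt{b\log N}/\eps.
\]
\end{theorem}

\begin{proof}
\emph{The offline bound.} Let $S_u$ be the set of points whose longest common prefix with $\sigma_{\le\ell}$ has length $u$. Each cell of round $t$ lies in $S_{t+j}$ for some $j\ge0$, and at most $n2^{-j}$ cells lie in $S_{t+j}$. For each such cell, let $R$ have a row equal to $2^{-(j+1)/2}$ times its indicator. Every column of $R$ has norm at most $1$. The cell receives independent noise with standard deviation $2^{(j+1)/2}$.

The error in round $t$ is at most the $\ell_1$ norm of the noise on its cells. This norm has mean $O(n)$ and is a $\sqrt{2n\ell}$-Lipschitz function of $g$. By Gaussian concentration, its maximum over the $\ell$ rounds has $L_p$ norm $O(n+\sqrt{n\ell(p+\log\ell)})=O(n)$.

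\emph{The online bound.} Put $k=\lfloor b/\eps\rfloor$ and $\theta=k\sqrt{\ell/b}/30$, so that $\theta\ge k$. We assume $\alpha\le n\theta/80$ and derive a contradiction.

Draw $\sigma$ uniformly, and independently draw $h$ uniformly from $[K]^N$, where $K$ is large. In each round, decode the answers into cell counts that agree with all of them to within $\alpha$, or into zeros if no such counts exist. If the answers are accurate, the decoded counts have $\ell_1$ error at most $4\alpha$. For a cell $v$ of round $t$, let $d(v)$ be its decoded count minus its count in $h$. With $v_t=\sigma_{\le t+\ell-1}$, define
\[
E_t=d(v_t1)-d(v_t0),\qquad\chi_t=2\sigma_{t+\ell}-1,\qquad Z=\sum_{t=1}^\ell\chi_t\psi(E_t),
\]
where $\psi$ clips its argument to $[-2\theta,2\theta]$.

First run the mechanism on $h$. The variables $E_1,\dots,E_t$ are determined by $h$, the coins of the mechanism, and $\sigma_{\le t+\ell-1}$. So $Z$ is a martingale sum, and Azuma's inequality gives $\Pr[Z\ge k\ell/4]\le e^{-7b}$. Given the answers up to round $t$, the string $v_t$ is uniform among $n/2$ possibilities. Hence $\Pr[|E_t|>\theta]\le0.1+8\alpha/(n\theta)\le0.2$. With probability at least $0.6$, therefore, at least half of the rounds have $|E_t|\le\theta$.

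Next run the mechanism on $h+ke_\sigma$, and still compute $Z$ relative to $h$. By group privacy,
\[
\Pr[Z\ge k\ell/4]\le e^b(e^{-7b}+\delta/\eps)<0.11.
\]
On the other hand, $(h+ke_\sigma,\sigma)$ is within total variation distance $k/K$ of $(h,\sigma)$. Up to this error, $Z$ is distributed like the following variable in the first experiment:
\[
\sum_t\chi_t\psi(E_t+k\chi_t)=\sum_t\chi_t\frac{\psi(E_t+k)+\psi(E_t-k)}2+\sum_t\frac{\psi(E_t+k)-\psi(E_t-k)}2.
\]
The first sum on the right is below $-k\ell/4$ with probability at most $e^{-7b}$. The terms of the second are nonnegative, and equal $k$ when $|E_t|\le\theta$. So $\Pr[Z\ge k\ell/4]\ge0.6-e^{-7}-k/K$, a contradiction.
\end{proof}

When $N^{-\Omega(1)}\le\delta\ll\eps^2$ we can take $b\asymp\log(1/\delta)$. The offline mechanism then has error $O(n\sqrt b/\eps)$, even at failure probability $1/N$, so the ratio is $\Omega(\sqrt{\log N})$.

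\section{Adaptive Private Query Release}
We first solve a finite version of the problem. The private input is a point $x$ in a known finite set $\cX\subset\R^N$. The queries come from a known finite set $\cQ\subset[-\kappa,\kappa]^N$. Each batch is nonempty and no query is repeated, so there are at most $|\cQ|$ rounds. Answers are rounded to integers and clipped to a fixed finite range that contains all the true answers, which adds at most $1$ to the error. There are then only finitely many deterministic analysts.

\subsection{Measurements and Tests}
\begin{definition}[Bounded strategy]
A strategy is \emph{$B$-bounded} if it accesses $x$ only through a bounded number of adaptively chosen moves of the following two kinds.
\begin{itemize}
\item A \emph{measurement} $\Delta\succeq0$ returns $\Delta^{1/2}x+g$, with a fresh $g$. For each $i$, the sum of $\Delta_{ii}$ over all measurements must be at most $B$.
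\item A \emph{test} $a\in\R^N$ raises an \emph{alarm} with probability $\frac12\exp(\iprod ax-\max_{y\in\cX}\iprod ay)$. It is allowed only if, for each $i$, the sum of $a_i^2$ over this test and all earlier tests that raised an alarm is at most $B$.
\end{itemize}
\end{definition}

Tests that raise no alarm use none of the budget, so there may be very many of them. The next lemma is proved in Appendix~\ref{app}.

\begin{lemma}[Privacy of bounded strategies]\label{lem:privacy}
Let $0<\eps,\delta\le1$ and $\tau=\eps/(10\sqrt B\log(4/\delta))$. Suppose that $x,x'\in\cX$ satisfy $x-x'=\pm\tau e_i$. For every $B$-bounded strategy, every analyst, and every event $S$ of transcripts, $\Pr_x[S]\le e^\eps\Pr_{x'}[S]+\delta/2$.
\end{lemma}

\subsection{Keeping the Posterior Subgaussian}
Fix a prior on pairs $(x,A)$, where $A$ is a deterministic analyst. We describe an idealized process that knows this prior and ignores the budget. It conditions on everything it has observed, including the queries. Let $\pi$ be the current posterior law of $x$, let $\bar x$ be its mean, and put
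\[
\Lambda(a)=\log\E_\pi e^{\iprod a{x-\bar x}}.
\]
Let $\Sigma=P^{-1}$, where $P$ is the matrix of Lemma~\ref{lem:geometry}. We call $\pi$ \emph{$s$-tame} if $\Lambda(a)\le1+\frac s2\|a\|_\Sigma^2$ for all $a$. Since $\cX$ is finite, $\pi$ is $s$-tame for all large $s$.

\begin{algorithm}[H]
\caption{One round of the idealized process}\label{alg:ideal}
\begin{algorithmic}[1]
\State Receive the batch and pass it to the algorithm of Lemma~\ref{lem:geometry}
\State For each step $P\gets P\pm\Delta$ of that algorithm, make the measurement $\Delta$
\While{$\pi$ is not $1$-tame}
\State Let $s\in\{1,2,4,\dots\}$ be the largest value for which $\pi$ is not $s$-tame
\State Make the test $a$ that maximizes $\Lambda(a)-\frac s2\|a\|_\Sigma^2$, breaking ties lexicographically
\EndWhile
\State Answer the batch as in Lemma~\ref{lem:accuracy}
\end{algorithmic}
\end{algorithm}

An alarm tilts $\pi$ by $e^{\iprod ax}$, so it moves $\bar x$ by $\nabla\Lambda(a)$. At the maximizer, $\nabla\Lambda(a)=s\Sigma a$. Therefore
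\begin{equation}\label{eq:shift}
\text{an alarm moves the posterior mean of }(Px)_i\text{ by exactly }sa_i.
\end{equation}
This identity ties the cost $a_i^2$ of each individual to a one-dimensional martingale.

\begin{lemma}[Cost of the alarms]\label{lem:cost}
For every $i$,
\[
\E\exp\Big(\frac1{384}\sum_{\text{\rm alarms}}a_i^2\Big)\le2^{C_1H+1}.
\]
Moreover, the process makes finitely many tests almost surely.
\end{lemma}

\begin{proof}
Number the events of the process (batches, measurements and tests) by $u$. Let $\cF_u$ be the history after event $u$, and let $\E_u$ be the corresponding conditional expectation. The measurement for a step $P\gets P\pm\Delta$ returns $y=\Delta^{1/2}x+g$. Summing over the steps so far, define
\[
W=Px-\sum\pm\Delta^{1/2}y=-\sum\pm\Delta^{1/2}g.
\]
Thus $W-Px$ is determined by the history. Given the past, $x$ and $A$, the increment of $W_i$ in a measurement is a centered Gaussian with variance $\Delta_{ii}$.

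Let $V$ be the running total of $\Delta_{ii}$. For an integer $0\le j\le C_1H$, \emph{window $j$} is the period during which $j\le V<j+1$. Fix $j$, and let $U$ be the sum of the increments of $W_i$ over the measurements after which $V<j+1$. At any time $u$ in the window, $U-W_i$ is a sum of future increments of total variance at most $1$. Hence
\begin{equation}\label{eq:future}
\E[U-W_i\mid\cF_u,x,A]=0,\qquad\E[e^{\theta(U-W_i)}\mid\cF_u,x,A]\le e^{\theta^2/2}\quad(\theta\in\R).
\end{equation}

\emph{A bounded potential.} Put $U_u=\E_uU$ and $\phi_s(z)=e^{z^2/(16s)}$, and define
\[
J_u(s,c)=\E_u\phi_s(U-c)-\phi_s(U_u-c)\in[0,\infty],\qquad
\Psi_u=\sum_{s\in\{1,2,4,\dots\}}\frac1s\min\Big\{3,\inf_{c\in\mathbb Q}J_u(s,c)\Big\}.
\]
Then $0\le\Psi_u\le6$. Convexity and the identity $e^{(y+z)^2}+e^{(y-z)^2}=2e^{y^2+z^2}\cosh(2yz)$ give
\[
\phi_s(z+d)-\phi_s(z)-\phi_s'(z)d\ge\phi_s(z+d)+\phi_s(z)-2\phi_s(z+d/2)\ge2\big(e^{d^2/(64s)}-1\big).
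\]
Apply this with $z=U_u-c$ and $d=U_{u+1}-U_u$, which has conditional mean zero. We obtain, for every $s$ and $c$,
\begin{equation}\label{eq:drop}
\E_uJ_{u+1}(s,c)+2\,\E_u\big[e^{d^2/(64s)}-1\big]\le J_u(s,c).
\end{equation}
It follows that each term of $\Psi_u$ is a supermartingale.

Suppose that event $u+1$ is a test $a$ in window $j$, chosen at level $s$. Then $\pi$ is $2s$-tame. Apply tameness to the vector $\theta Pe_i$, and use $P_{ii}\le1$ and \eqref{eq:future}. This gives $\E_ue^{\theta(U-U_u)}\le e^{1+2s\theta^2}$. Now take $\theta=\xi/\sqrt{8s}$ and average over a standard Gaussian $\xi$ to get
\[
\E_u\phi_s(U-U_u)\le e\,\E e^{\xi^2/4}=e\sqrt2<4.
\]
Since $J_u(s,c)$ is continuous in $c$, we have $\inf_{c\in\mathbb Q}J_u(s,c)<3$. So the truncation at $3$ is inactive at level $s$. By \eqref{eq:shift} and \eqref{eq:future}, an alarm makes $d=sa_i$, and then
\[
\frac2s\big(e^{d^2/(64s)}-1\big)\ge12\big(e^{a_i^2/384}-1\big).
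\]
Let $X_u=e^{a_i^2/384}-1$ if event $u$ is a test $a$ in window $j$ that raises an alarm, and let $X_u=0$ otherwise. By \eqref{eq:drop}, $\E_u\Psi_{u+1}\le\Psi_u-12\,\E_uX_{u+1}$ for all $u$. Therefore
\[
\E_u\sum_{v>u}X_v\le\frac12\qquad\text{for all }u.
\]

\emph{The exponential moment.} We use the argument of Khas'minskii \cite{Kha59}. Over any finite horizon,
\[
\prod_{v>u}(1+X_v)=1+\sum_{v>u}X_v\prod_{v'>v}(1+X_{v'}).
\]
Backward induction on $u$ shows that $\E_u\prod_{v>u}(1+X_v)\le2$, and monotone convergence removes the horizon. The windows are consecutive and begin at stopping times. Conditioning on the start of each window in turn, from last to first, gives the stated bound.

\emph{Termination.} There are finitely many rounds, and $\Sigma$ is fixed while the tests of a round are made. Each test satisfies $1+\frac12\|a\|_\Sigma^2\le\Lambda(a)\le\|a\|_2\diam\cX$. Within a round, $\|a\|_2$ is therefore bounded above and bounded away from zero, and the alarm probability is bounded away from zero. Infinitely many tests would almost surely make $\sum_{\text{alarms}}\|a\|_2^2$ infinite, contradicting the bound just proved.
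\end{proof}

\begin{lemma}[Accuracy]\label{lem:accuracy}
The process can choose its answers so that, with probability at least $1-\beta/4$, the error in every round $t$ is $O(\max\{1,\lambda_{p_t}(Q_t)\})$.
\end{lemma}

\begin{proof}
An \emph{epoch} is a maximal run of rounds with the same pair $(P,\alpha)$. Suppose that the $k$-th epoch begins in round $t_0$, and put $p=p_{t_0}$. We have $k\le t_0$, and $k\lesssim NH^2$ by Lemma~\ref{lem:geometry}(c). Hence $\log(k^2/\beta)\lesssim p$.

During the epoch, apply Lemma~\ref{lem:chaining} with the norm $\|\cdot\|_\Sigma$, this value of $p$, and $w=16\alpha$. Its hypothesis holds by Lemma~\ref{lem:geometry}(a). When a vector $v$ is first used at level $j$, estimate $\iprod vx$ by $\iprod v{\bar x}$ and store this estimate. Answer $q$ with the sum of the stored estimates for the vectors $v_j(q)$.

The posterior is $1$-tame whenever an estimate is made, and $v$ is determined by the history. So the estimate errs by more than $C_22^{j/2}\|v\|_\Sigma$ with conditional probability at most $2e^{1-C_2^22^j/2}$. For a large constant $C_2$, the probability that this ever happens in the epoch is at most
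\[
\sum_{j:\,2^j\ge p}2^{2^{j+3}}\cdot2e^{1-C_2^22^j/2}\le e^{-C_2^2p/4}\le\frac\beta{8k^2}.
\]
These bounds sum to less than $\beta/4$. Outside these events, the error on each query $q$ is at most $1+C_2\sum_j2^{j/2}\|v_j(q)\|_\Sigma\lesssim\alpha$.
\end{proof}

\subsection{The Main Algorithm}
We now restore the budget and remove the prior.

\begin{lemma}\label{lem:minimax}
For some $B=O(H)$, there is a mixture of $B$-bounded strategies with the following property. For every $x\in\cX$ and every analyst, with probability at least $1-\beta$, the error in every round $t$ is $O(\max\{1,\lambda_{p_t}(Q_t)\})$.
\end{lemma}

\begin{proof}
Fix a prior, and put $B=384\log(4N2^{C_1H+1}/\beta)$. Since $B\ge C_1H$, the measurements of Algorithm~\ref{alg:ideal} are within budget. By Lemma~\ref{lem:cost} and Markov's inequality, with probability at least $1-\beta/4$ we have $\sum_{\text{alarms}}a_i^2\le B$ for all $i$. Choose $n_0$ so that the process has more than $n_0$ events with probability at most $\beta/4$.

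Consider the strategy that follows the process, with two changes. If a test is not allowed, the strategy skips it and continues as though the test had raised no alarm. After $n_0$ events, or on receiving a batch of posterior probability zero, it stops accessing $x$ and answers $0$ from then on. This strategy is $B$-bounded. Under the natural coupling, it agrees with the process unless an alarm of the process exceeds the budget or the process has more than $n_0$ events. By Lemma~\ref{lem:accuracy}, its failure probability under the prior is at most $3\beta/4$.

Associate with each mixture of $B$-bounded strategies its vector of failure probabilities, indexed by the finitely many pairs $(x,A)$. These vectors form a convex set. If it contained no vector with all coordinates at most $\beta$, a separating hyperplane would give a prior under which every strategy fails with probability at least $\beta$. We have just ruled this out. Finally, a randomized analyst is a mixture of deterministic ones.
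\end{proof}

\begin{algorithm}[H]
\caption{Online Query Release}\label{alg:main}
\begin{algorithmic}[1]
\Require Histogram $h$; $B$ from Lemma~\ref{lem:minimax}; $\tau$ from Lemma~\ref{lem:privacy}; $K=\lceil2/\delta\rceil$; $\zeta=1/(NK\sqrt H)$
\State Draw $z$ uniformly from $[K]^N$, and set $\tilde h\gets h-z$ and $x\gets\tau z$
\State Start the strategy of Lemma~\ref{lem:minimax} on $x$, with $\cX=\tau[K]^N$ and $\cQ=\zeta\mathbb Z^N\cap[-\kappa,\kappa]^N$
\For{each batch}
\State Round each query $q$ toward zero to a point $\tilde q\in\cQ$
\State Pass the rounded queries not seen before, if any, to the strategy, and store its answers $o(\tilde q)$
\State Answer each query $q$ with $\iprod q{\tilde h}+o(\tilde q)/\tau$
\EndFor
\end{algorithmic}
\end{algorithm}

\begin{theorem}[Main Upper Bound, Formal]\label{thm:ub}
Let $N\ge2$, $\kappa\ge1$, $0<\eps\le1$, and $0<\delta,\beta\le1/10$. Algorithm~\ref{alg:main} is $(\eps,\delta)$-differentially private. Fix any dataset and any adaptive analyst who submits arbitrarily many batches of queries with values in $[-\kappa,\kappa]$. With probability at least $1-\beta$, for all $t$, every query of round $t$ is answered with error
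\[
O\Big(\frac{\log(1/\delta)}\eps\sqrt{\log\frac{N\kappa}\beta}\cdot\max\{1,\lambda_{p_t}(Q_t)\}\Big),\qquad p_t=\log\frac{\min\{t,N\kappa\}}\beta.
\]
\end{theorem}

\begin{proof}
\emph{Privacy.} We may reveal $\tilde h$ to the analyst. Let $h'=h\pm e_i$. Except with probability $1/K\le\delta/2$, the value of $\tilde h$ drawn under $h$ is also possible under $h'$, and has the same probability there. Given such a value, the two private points lie in $\cX$ and differ by $\pm\tau e_i$. The transcript is a post-processing of $\tilde h$ and the interaction with the strategy, so Lemma~\ref{lem:privacy} gives $(\eps,\delta)$-differential privacy.

\emph{Accuracy.} Condition on $z$ and on the coins of the analyst. The analyst, together with the rounding and storing of queries, is then a deterministic analyst for the finite problem. The error on $q$ is at most
\[
|\iprod{q-\tilde q}z|+|o(\tilde q)-\iprod{\tilde q}x|/\tau,
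\]
and the first term is at most $\zeta NK\le1$.

Let $\tilde Q_t$ be the rounded version of $Q_t$, and let $Q_t=LR$ with $\|R\|_{1\to2}\le1$. Then $\tilde Q_t$ has a factorization whose left factor is $\sqrt2\,(L,\ \tilde Q_t-Q_t)$ and whose right factor is $R/\sqrt2$ stacked on $I/\sqrt2$. Hence
\[
\lambda_{p_t}(\tilde Q_t)\le\sqrt2\big(\lambda_{p_t}(Q_t)+\zeta N\sqrt{p_t}\big)\le\sqrt2\big(\lambda_{p_t}(Q_t)+1\big).
\]
By round $t$, the strategy has seen at most $t$ batches, and only rows of $\tilde Q_t$. The bound now follows from Lemma~\ref{lem:minimax} and $1/\tau\lesssim\sqrt H\log(1/\delta)/\eps$.
\end{proof}

For counting queries we take $\kappa=1$. Then $\lambda_p(Q_t)\ge1$ unless all the queries are zero, and Theorem~\ref{thm:ub-informal} follows.

\begin{remark}
No bound on the queries has to be known in advance. Scale the first nonzero query to have $\ell_\infty$ norm $1$. Run the mechanism with $\kappa_j=2^{2^j}$ and with $\eps,\delta,\beta$ divided by $2j^2$, starting from $j=1$. Restart with a larger $j$ whenever a query leaves the range. If the entries seen so far are at most $\kappa\ge4$ in absolute value, this costs a further factor $(\log\log\kappa+1)^{O(1)}$.
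\end{remark}

\subsection{Comparison with Arbitrary Offline Mechanisms}
Let $\opt(Q)$ be the infimum of all $\alpha$ such that some offline $(\eps,\delta)$-differentially private mechanism answers $Q$ with maximum error at most $\alpha$, with probability $9/10$, on every dataset.

\begin{corollary}\label{cor:opt}
Let $0<\delta\le\eps\le1/10$, $N\ge10$ and $\beta=1/N$. On adaptively chosen counting queries, with probability at least $1-\beta$, the error of Algorithm~\ref{alg:main} in every round $t$ is $O(\log^{9/2}N\log(1/\delta))\cdot\opt(Q_t)$. (Zero queries are answered with $0$.)
\end{corollary}

\begin{proof}
By Theorem~\ref{thm:ub}, the second inequality of \eqref{eq:compare}, and Theorem~\ref{thm:dntt}, it suffices to show that $\herdisc(Q)\lesssim\eps\log N\cdot\opt(Q)$. This is the reconstruction bound of Muthukrishnan and Nikolov \cite{MN12}, and we include the short argument.

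Take a mechanism with error $\alpha$, a set $S\subseteq[N]$, and $k=\lfloor1/(10\eps)\rfloor$. Run the mechanism on the histogram $kx$, where $x$ is uniform in $\{0,1\}^S$. Draw $x'$ from the posterior of $x$ given the output. With probability at least $0.8$, both $x$ and $x'$ are consistent with the output, and then $\|Q_S(x-x')\|_\infty\le2\alpha/k$.

Flipping one bit of $x$ changes the law of $x'$ by at most $k(\eps+\delta)\le0.2$ in total variation. So $\Pr[x_i'\ne x_i]\ge0.4$ for each $i\in S$. Some outcome therefore gives a vector $x-x'\in\{-1,0,1\}^S$ with at least $|S|/5$ nonzero entries and discrepancy at most $2\alpha/k$. Repeating on the uncolored coordinates $O(\log N)$ times colors all of $S$.
\end{proof}

\appendix
\section{Additional Proofs}\label{app}
\begin{proof}[Proof of Lemma~\ref{lem:matrix}]
We use three standard facts \cite{Bha97}: the function $z^{2/3}$ is operator monotone, the divided-difference (L\"owner) matrices of an operator monotone function are positive semidefinite, and Schatten quasi-norms satisfy H\"older's inequality.

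(i) The first claim follows from the formula for $P$ and operator monotonicity. The second follows by differentiating $\tr(DP)=\tr(Y^{1/2}DY^{1/2})^{1/3}$.

(ii) Write $\tilde X=D^{1/2}XD^{1/2}$. Then $\tilde P^3=\tilde Y$, and the derivative of $\tilde Y$ is $\tilde P\tilde M+\tilde M\tilde P$. In an eigenbasis of $\tilde P$ with eigenvalues $\nu_j$, the derivative of $\tilde P$ has entries
\[
\frac{\nu_j+\nu_k}{\nu_j^2+\nu_j\nu_k+\nu_k^2}\,\tilde M_{jk}.
\]
The multipliers form the L\"owner matrix of $z^{2/3}$ at the points $\nu_j^3$. By the Schur product theorem, $\dot P\succeq0$. Taking the trace gives $\tr(D\dot P)=\frac23\tr(\tilde M\tilde P^{-1})=\frac23\tr(MP^{-1})$.

For the last claim, put $G=P^{1/2}DP$ and $G'=P^{-1/2}M$. Then
\[
Y+s\dot Y=(G+sG')^T(G+sG')+O(s^2).
\]
So $\|Y^{1/2}S\|_{\tr}=\tr(SYS)^{1/2}$ has the same derivative as $\|(G+sG')S\|_{\tr}$ at $s=0$. This derivative is at most $\|G'S\|_{\tr}$.

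(iii) We have $\tr(DP)=\|Y^{1/2}D^{1/2}\|_{2/3}^{2/3}$, in the Schatten quasi-norm. Write $Y^{1/2}D^{1/2}=(Y^{1/2}S)(S^{-1}D^{1/2})$. H\"older's inequality gives
\[
\tr(DP)\le\|Y^{1/2}S\|_{\tr}^{2/3}\,\tr(DS^{-2})^{1/3},
\]
and the arithmetic--geometric mean inequality finishes the proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:privacy}]
Fix the coins of the analyst and of the strategy. Put $\mu=\log(4/\delta)/\eps$, so that $\mu\ge1$ and $\mu\tau\sqrt B=1/10$. Let $\mathcal L$ be the log-likelihood ratio of the outcomes of all moves under $x$ and $x'$. All expectations are under $x$. Charge $\mu^2\tau^2\Delta_{ii}$ for each measurement, and $6\mu^2\tau^2a_i^2$ for each test that raises an alarm. We show that $\exp(\mu\mathcal L-\text{total charge})$ is a supermartingale.

A measurement multiplies $e^{\mu\mathcal L}$ by a factor with mean $e^{\mu(\mu+1)\tau^2\Delta_{ii}/2}$, which its charge covers.

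For a test, let $r\le1/2$ be the alarm probability under $x$. Put $z=\iprod a{x-x'}$ and $y=\mu z$. The test is allowed, so $|y|\le1/10$. The alarm probability under $x'$ is $re^{-z}$. With $w=r(1-e^{-z})/(1-r)$, we need to show that
\begin{equation}\label{eq:test}
re^{y-6y^2}+(1-r)(1+w)^{-\mu}\le1.
\end{equation}
We have $\mu|w|\le1.1|y|\,r/(1-r)\le0.11$, so Taylor's theorem gives $(1+w)^{-\mu}\le1-\mu w+2\mu^2w^2$. Also $\mu(1-e^{-z})\ge y-y^2$. Hence
\[
(1-r)(1+w)^{-\mu}\le1-r(1+y-4y^2).
\]
Since $\log(1+y-4y^2)\ge y-6y^2$ for $|y|\le1/10$, inequality \eqref{eq:test} follows.

The total charge is at most $7\mu^2\tau^2B=0.07$, so $\E e^{\mu\mathcal L}\le2$. Therefore $\Pr[\mathcal L>\eps]\le2e^{-\mu\eps}=\delta/2$, which implies the lemma.
\end{proof}

\end{document}
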